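# A short proof of near-optimal sparsification for weighted stochastic matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Derakhshan and Saneian proved that O(1/p) non-adaptive queries per vertex give a 0.681-approximation for weighted stochastic matching. We give a short, self-contained proof that also raises the ratio to 1 − ε, with O(1/(ε³p)) queries per vertex. The proof passes to the edge weights that are worst for the sparsifier. For these weights, the endpoints of every rarely sampled edge of positive weight are strongly anticorrelated, and a maximum-weight matching has few such pairs.

## 1. Introduction

Let $G=(V,E)$ be a finite simple graph with weights $w_e\ge0$ and probabilities $p_e\in(0,1]$, and let $p=\min_e p_e$. The *realization* $S\subseteq E$ contains each edge $e$ independently with probability $p_e$. For $A\subseteq E$, let $\nu(A)$ be the maximum weight of a matching in $A$, and put $\mathrm{OPT}=\mathbb E\,\nu(S)$. The task is to choose, without seeing $S$, a subgraph $Q$ of small maximum degree for which $\mathbb E\,\nu(Q\cap S)$ is close to $\mathrm{OPT}$.

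### Previous results

The problem is due to Blum et al. [1]. Any constant ratio requires degree $\Omega(1/p)$ [2].

For weighted graphs, Behnezhad, Farhadi, Hajiaghayi and Reyhani [3] obtained ratio 0.501 with degree $O(\log(1/p)/p)$. Dughmi, Kalayci and Patel [4] obtained 0.536 with degree $O(1/p)$. Behnezhad and Derakhshan [5] obtained $1-\varepsilon$, with a degree bound that is not polynomial in $1/p$. To my knowledge, the best previous weighted result with degree $O(1/p)$ is the ratio **0.681** of Derakhshan and Saneian [6].

For unweighted graphs, following [7, 8], Behnezhad [9] recently obtained ratio $1-\varepsilon$ with degree $O(\log(1/\varepsilon)/(\varepsilon^4p))$. A more intricate variant in the same paper gives degree $O(\varepsilon^{-2}p^{-1}+\varepsilon^{-3})$. The key lemma there preserves vertex marginals rather than edge marginals, so as stated it does not control edge weights.

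### The result

**Theorem.** *Let $0<\varepsilon<1/4$ and $t=\lceil 3/(\varepsilon^3p)\rceil$. There is a randomized algorithm, making $t|E|$ maximum-weight matching computations, that always outputs a subgraph $Q$ of maximum degree at most $4t$ and satisfies*
$$\mathbb E\,\nu(Q\cap S)\ge(1-4\varepsilon)\,\mathrm{OPT}.$$

Taking $\varepsilon=1/13$ gives degree $O(1/p)$ and ratio $9/13>0.681$. This proves the main theorem of [6] in full: general graphs, arbitrary weights and unequal probabilities. The running time is polynomial, since one can output $E$ when $4t\ge|V|$.

### What is new, and what is borrowed

The proofs in [6] and [9] share one plan. They construct a matching with weak correlations on the frequently used edges, extend it by a fractional matching on the other edges, bound the variance of the vertex loads, repair the overloaded vertices, and round using Edmonds' description of the matching polytope. For the first step, [6] uses a contention resolution scheme from online matching. The proof in [9] uses an iterative calibration of vertex weights, followed by a limit of distributions.

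The proof below needs none of these constructions. Its tools are swaps along alternating paths and the orthogonality of martingale differences.

Two ingredients come from Behnezhad [9]. Lemma 1 is the edge-weight version of his covariance estimate, with the same martingale proof. He also uses a potential of the form "expected optimum under randomly perturbed weights, minus a linear term". Weights are tuned to control vertex loads in [10] as well. Sampling edges from simulated optima is due to [3], and the role of correlations between endpoints was identified in [7]. Lemma 2 collects standard exchange facts. Both lemmas are proved here.

There are two new steps.

1. We minimize the potential over *edge weights of the already sparsified graph*. At the minimum, the covariance estimate shows that rarely sampled edges contribute almost nothing. No matching has to be built on them.
2. We handle arbitrary weights by subtracting $s$ from every weight and integrating over $s$.

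## 2. Two lemmas on maximum-weight matchings

For $y\in\mathbb R^E$ and $A\subseteq E$, write $y(A)=\sum_{e\in A}y_e$. Let $\mu(y)$ be the maximum of $y(M)$ over all matchings $M$, including the empty one. Let $M(y)$ be a maximizer that uses only edges of positive weight, with ties broken by a fixed rule. A vertex is *free* in a matching if the matching does not cover it.

Call $y$ *generic* if distinct sets of positive-weight edges have distinct total weights. A random vector whose coordinates are independent and have no atoms in $(0,\infty)$ is almost surely generic.

Each component $P$ of the symmetric difference of two matchings $M,M'$ is an alternating path or cycle. *Swapping* $P$, that is, exchanging $M\cap P$ with $M'\cap P$, produces two matchings again.

**Lemma 1.** *Let $Y\in\mathbb R^E$ have independent coordinates with no atoms in $(0,\infty)$. Let $a_v$ be the indicator that $v$ is free in $M(Y)$. Then, summing over unordered pairs of distinct vertices,*
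$$\sum_{\{u,v\}}|\operatorname{Cov}(a_u,a_v)|\le4\,\mathbb E|M(Y)|.$$

*Proof.* Write $a(y)\in\{0,1\}^V$ for the indicator vector of the vertices free in $M(y)$. Suppose that generic vectors $y,y'$ differ only at the edge $e$. If a component of $M(y)\triangle M(y')$ avoided $e$, the optimality of both matchings would force its two sides to have equal weight, contradicting genericity. So there is at most one component, and it contains $e$. Only the ends of a path can change status, so
$$\|a(y)-a(y')\|_1\le2\cdot\mathbf 1[e\in M(y)\cup M(y')].$$

Number the edges $1,\dots,m$, and let $Y^{(i)}$ be $Y$ with coordinate $i$ independently resampled. The Doob martingale of $a(Y)$ has differences
$$D_i=\mathbb E\big[a(Y)-a(Y^{(i)})\mid Y_1,\dots,Y_i\big].$$
By the previous inequality, $\|D_i\|_1\le2$ and $\mathbb E\|D_i\|_1\le4\Pr[i\in M(Y)]$. Martingale differences are orthogonal, so $\operatorname{Cov}(a_u,a_v)=\sum_i\mathbb E[D_{i,u}D_{i,v}]$. Therefore
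$$\sum_{\{u,v\}}|\operatorname{Cov}(a_u,a_v)|\le\frac12\sum_i\mathbb E\|D_i\|_1^2\le\sum_i\mathbb E\|D_i\|_1\le4\,\mathbb E|M(Y)|.\qquad\square$$

Write $y-s$ for the vector with coordinates $y_e-s$.

**Lemma 2.** *Let $y$ be generic, let $M=M(y)$, and let $M_s=M(y-s)$ for $s>0$.*

*(a) Every vertex free in $M$ is free in $M_s$.*

*(b) If $u$ and $v$ are free in $M_s$, then some matching in which $u$ and $v$ are free has $y$-weight at least $\mu(y)-2s$.*

*(c) $\int_0^\infty|M_s|\,ds=\mu(y)$.*

*Proof.* Every component $P$ of $M\triangle M_s$ satisfies
$$0<y(M\cap P)-y(M_s\cap P)\le s\,\big(|M\cap P|-|M_s\cap P|\big).$$
The first inequality follows from the optimality of $M$ and genericity, and the second from the optimality of $M_s$. Hence $P$ is a path whose first and last edges lie in $M$. So $M$ covers every vertex of $P$, which gives (a).

The right-hand side equals $s$, so swapping $P$ costs $M$ at most $s$. Swapping the at most two components that contain $u$ or $v$ gives (b).

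Finally, $s\mapsto\mu(y-s)$ is continuous and piecewise linear. It has slope $-|M_s|$ away from its breakpoints, equals $\mu(y)$ at $0$, and vanishes for large $s$. This gives (c). $\square$

## 3. The algorithm

Fix a deterministic polynomial-time algorithm that returns a maximum $w$-weight matching $M^*(A)$ in any $A\subseteq E$.

> 1. For each edge $e$ separately, simulate $t$ fresh independent realizations. Put $e$ in $R$ if $M^*$ selects $e$ in at least one of them.
> 2. Obtain $Q$ from $R$ by deleting every edge that has an endpoint of $R$-degree greater than $4t$.

This is the sampling rule of [3, 6], modified so that different edges are sampled independently. The degree bound holds by construction.

Let $x_e=\Pr[e\in M^*(S)]$. Then $\mathrm{OPT}=w\cdot x$, and $\sum_{e\ni v}x_e\le1$ for every vertex $v$. The set $R$ is independent of $S$, and it contains each edge independently with probability $q_e=1-(1-x_e)^t$. Define the set of *rarely sampled* edges by
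$$N=\{e:0<q_e<1-\varepsilon\}.$$

The union bound gives $q_e\le tx_e$. Considering exactly one success among the $t$ trials gives $q_e\ge tx_e(1-x_e)^{t-1}\ge tx_e(1-q_e)$. For $e\in N$ this implies $x_e\le q_e/(\varepsilon t)$. Thus
$$q_e\le tx_e,\qquad x_e(1-q_e)\le\frac1t,\qquad\text{and}\qquad \frac{x_e}{p_eq_e}\le\varepsilon^2\ \text{ for }e\in N.\tag{1}$$

## 4. Proof of the theorem

Set $\xi_e=0$ if $e\notin R\cap S$. Otherwise draw $\xi_e$ uniformly from $[1,1+\varepsilon]$, using fresh randomness. This perturbation serves only to break ties. The variables $\xi_e$ are independent, and $\Pr[\xi_e\ge1]=p_eq_e$.

For $\theta$ in the box $\prod_e[0,w_e]$, let $\theta\xi$ denote the coordinatewise product, and define
$$F(\theta)=\mathbb E\,\mu(\theta\xi),\qquad\Phi(\theta)=F(\theta)-(1-2\varepsilon)\,\theta\cdot x.$$
The function $\Phi$ is continuous, so it attains its minimum on the box. **Fix a minimizer $\theta$.** We will show that $\Phi(\theta)\ge0$, and hence that $\Phi(w)\ge0$.

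Put $Y=\theta\xi$, $M=M(Y)$ and $M_s=M(Y-s)$. The vector $\theta$ is deterministic. So $Y$ is almost surely generic, and $Y-s$ satisfies the hypothesis of Lemma 1 for every $s>0$.

### Step 1. Every vertex is often free

We claim that every edge satisfies
$$\Pr[e\in M]\le(1-2\varepsilon)x_e.\tag{2}$$
If $\theta_e=0$, then $e$ is never in $M$. Otherwise, decrease $\theta_e$ by $h>0$. This decreases $\mu(Y)$ by an amount between $0$ and $(1+\varepsilon)h$. For generic $Y$, the decrease is exactly $h\,\xi_e\mathbf 1[e\in M]$ once $h$ is small enough. By bounded convergence, the left derivative of $F$ in coordinate $e$ is
$$\mathbb E\big[\xi_e\mathbf 1[e\in M]\big]\ge\Pr[e\in M].$$
Since $\theta$ minimizes $\Phi$, this derivative is at most $(1-2\varepsilon)x_e$. This proves (2).

Summing (2) over the edges at a vertex $v$ and applying Lemma 2(a), we get, for every $s>0$,
$$\Pr[v\text{ is free in }M_s]\ge\Pr[v\text{ is free in }M]\ge2\varepsilon.\tag{3}$$

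### Step 2. The ends of a rarely sampled edge are seldom both free

Let $e=uv\in N$ and $0<s<\theta_e/2$. Let $B$ be the event that there is a matching $L$, in which $u$ and $v$ are free, such that
$$Y(L)+\theta_e>\max\{Y(L'):L'\text{ is a matching and }e\notin L'\}.$$
This event does not involve $Y_e$, so it is independent of $\xi_e$.

If $B$ holds and $\xi_e\ge1$, then $L\cup\{e\}$ is heavier than every matching that avoids $e$, so $e\in M$. Hence $\Pr[B]\,p_eq_e\le x_e$ by (2).

On the other hand, if $u$ and $v$ are free in $M_s$, then $B$ holds by Lemma 2(b), because $2s<\theta_e$. Using (1),
$$\Pr[u\text{ and }v\text{ are free in }M_s]\le\Pr[B]\le\frac{x_e}{p_eq_e}\le\varepsilon^2.\tag{4}$$

### Step 3. Rarely sampled edges have little weight

Fix $s>0$, and consider any $e=uv\in N$ with $\theta_e>2s$. By (3) and (4), the indicators that $u$ and $v$ are free in $M_s$ have covariance at most $\varepsilon^2-(2\varepsilon)^2=-3\varepsilon^2$. Distinct edges give distinct pairs, so Lemma 1 applied to $Y-s$ gives
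$$3\varepsilon^2\,\big|\{e\in N:\theta_e>2s\}\big|\le4\,\mathbb E|M_s|.$$
Integrate over $s>0$. By Lemma 2(c), the result is $\frac32\varepsilon^2\sum_{e\in N}\theta_e\le4F(\theta)$. Since $t\ge3/\varepsilon^3$,
$$\frac1t\sum_{e\in N}\theta_e\le\varepsilon F(\theta).\tag{5}$$

### Step 4. The sample $R$ is nearly optimal

The matching $M^*(S)\cap R$ contains $e$ with probability $x_eq_e$, and $\xi_e\ge1$ on all its edges. Hence
$$F(\theta)\ge\sum_e\theta_ex_eq_e=\theta\cdot x-\sum_e\theta_ex_e(1-q_e).$$
For $e\notin N$, either $x_e=0$ or $q_e\ge1-\varepsilon$, so $x_e(1-q_e)\le\varepsilon x_e$. For $e\in N$, we have $x_e(1-q_e)\le1/t$ by (1). Together with (5), this gives
$$F(\theta)\ge(1-\varepsilon)\,\theta\cdot x-\varepsilon F(\theta).$$
Since $\frac{1-\varepsilon}{1+\varepsilon}\ge1-2\varepsilon$, it follows that $\Phi(\theta)\ge0$. By minimality, $\Phi(w)\ge0$. As $\xi$ is at most $1+\varepsilon$ and vanishes outside $R\cap S$,
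$$\mathbb E\,\nu(R\cap S)\ge\frac{F(w)}{1+\varepsilon}\ge\frac{1-2\varepsilon}{1+\varepsilon}\,\mathrm{OPT}\ge(1-3\varepsilon)\,\mathrm{OPT}.\tag{6}$$

### Step 5. Capping the degrees costs little

By (1), the probabilities $q_e$ at any vertex sum to at most $t$. An edge of $R$ is deleted only if one of its ends has at least $4t$ other edges in $R$. By independence and a union bound over sets of $4t$ edges,
$$\Pr[e\in R\setminus Q]\le q_e\cdot\frac{2\,t^{4t}}{(4t)!}\le tx_e\cdot2\cdot4^{-t}\le\frac{2x_e}{t}\le\varepsilon x_e.$$
Here we used $k!\ge k^k\exp(-k)$, $\exp(4)<64$ and $t^2\le4^t$. Thus $\mathbb E\,w(R\setminus Q)\le\varepsilon\,\mathrm{OPT}$.

Since $\nu(Q\cap S)\ge\nu(R\cap S)-w(R\setminus Q)$, inequality (6) gives
$$\mathbb E\,\nu(Q\cap S)\ge(1-4\varepsilon)\,\mathrm{OPT}.\qquad\blacksquare$$

**Remark.** Section 4 uses only that $R$ samples edges independently of each other and of $S$, that (1) holds, that $q_e=0$ implies $x_e=0$, and that $t\ge3/\varepsilon^3$. If the values $x_e$ are available, all these conditions are met by
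$$q_e=\min\{1,tx_e\},\qquad t=\lceil\varepsilon^{-2}p^{-1}+3\varepsilon^{-3}\rceil.$$
So the sharper degree bound $O(\varepsilon^{-2}p^{-1}+\varepsilon^{-3})$ of [9] also holds for weighted graphs.
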